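\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,top=3.5cm,right=3.2cm,bottom=3.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}

\title{Brownian motion and non-abelian windings on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

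\begin{document}
\maketitle

\begin{abstract}
We prove a non-abelian form of Spitzer's winding theorem in every dimension. A Brownian path on a compact Riemannian manifold defines an element of the fundamental group of the complement of any subanalytic set of codimension two. We show that its size grows like $t\log t$, with an explicit constant, and has explicit $1$-stable fluctuations. The size can be any word length in a non-elementary relatively hyperbolic group or a mapping class group, or the Cartan projection of a Zariski dense reductive monodromy representation. For word lengths we also obtain the almost sure lower limit and an integral test. As an application, we find the limit law of the crossing number of a braid traced by Brownian motion on the complex full flag manifold, jointly with the stochastic areas.
\end{abstract}

\tableofcontents

\section{Introduction}

Since Spitzer's theorem \cite{Spi}, the Cauchy distribution has been the signature of Brownian windings. It appears in the windings around several points of the plane \cite{PY}, around curves in space \cite{LGY}, around the punctures of a Riemann surface \cite{Wat}, and around Euclidean submanifolds of codimension two \cite{FLJ}. Windings are closely tied to L\'evy's stochastic area, and both have been studied on many homogeneous spaces \cite{BDW}. Baudoin, Demni, Kuijper and Wang \cite{BDKW} proved that the $n$ stochastic areas on the complex full flag manifold, divided by $t$, converge to independent Cauchy variables. They deduced the same law for the simultaneous windings of a spherical Brownian motion around the coordinate hyperplanes.

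Winding numbers only record the homology class of a path. The full record of how the path is tangled around an obstacle is its homotopy class, whose study goes back to It\^o and McKean \cite{IM}; see also \cite{LM}. For the thrice punctured sphere, Gruet \cite{Gru} showed that the length of the Brownian word has lower limit of order $t\log t$ and described its upper functions by an integral test. Hussenot Desenonges \cite{Hus} studied the upper and lower classes of $\mathrm{PSL}_2(\C)$ monodromies on punctured surfaces. Nechaev and Voituriez \cite{NV} considered braids with three strands by a reduction to the twice punctured plane. Other planar models are treated in \cite{BTV,Sau}, and word lengths along Teichm\"uller geodesics in \cite{GMT}. These works on Brownian paths are two-dimensional. We know of no earlier limit law for the length of the Brownian word in a knot group or in a braid group with an arbitrary number of strands.

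This paper gives such a law in all dimensions. Let $M$ be a compact Riemannian manifold and $Z$ a subanalytic subset of codimension two, with arbitrary singularities. Let $\gamma_t\in\pi_1(M\setminus Z)$ be the class of the Brownian path up to time $t$. We measure it by a subadditive function $\ell$ and put $\tau(g)=\lim_k\ell(g^k)/k$. Under a purely group-theoretic condition on $\ell$, we prove that, in probability,
\begin{equation}\label{eq:Lambda}
\frac{\ell(\gamma_t)}{t\log t}\longrightarrow\Lambda:=\frac1{2\pi}\sum_j\frac{\mathcal H^{d-2}(Z_j)}{\Vol(M)}\big(\tau(\mu_j)+\tau(\mu_j^{-1})\big).
\end{equation}
Here $d=\dim M$, the $Z_j$ are the components of the regular part of $Z$, and the $\mu_j$ are their meridians. Theorem \ref{thm:main} shows that the fluctuations are of order $t$ and converge to a $1$-stable process, which is explicit up to a drift. For a homomorphism $\ell$ we have $\Lambda=0$, and the limit is the classical Cauchy law. For a word length the limit is totally skewed. Theorem \ref{thm:as} extends Gruet's almost sure results to this setting.

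We verify the condition for every word metric on a non-elementary relatively hyperbolic group or a mapping class group. We also verify it for the Cartan projection of any Zariski dense representation in a connected reductive group. Thus the word length in the group of a hyperbolic knot $Z\subset\mathbb S^3$, in Wirtinger generators, is equivalent to $\mathrm{length}(Z)\,t\log t/(\pi\Vol(\mathbb S^3))$. For a flat bundle with Zariski dense reductive monodromy, the whole Lyapunov spectrum at the scale $t\log t$ is computed from the local monodromies. On the flag manifold, one row of the affine coordinates of \cite{BDKW} consists of $n$ points moving on the Riemann sphere. For $n\ge4$, the minimal number of crossings of the braid that they trace is equivalent to
\[
\frac{2n(n-1)(n-2)}{\pi^2}\,t\log t,
\]
and its fluctuations are asymptotically independent of the stochastic areas.

The proof has an analytic part and a group-theoretic part. We first cut the path at a scale adapted to the singularities of $Z$. This shows that $\gamma_t$ follows a random walk whose large steps are essentially single powers of meridians. The martingale used there is a local version of the exponential martingales of \cite{BDW,BDKW}. We then show that the total cancellation in this walk is only linear in time. The comparison of the size of a product with the sum of the sizes of its factors was used by P\'eneau \cite{Pen} to obtain stable laws for independent random matrices. The dyadic analysis of cancellations follows Mathieu and Sisto \cite{MS}, and our condition on $\ell$ is inspired by the Schottky sets of \cite{AMS,Gou}. To handle word metrics despite the infinite first moment, we plant a short random word in the walk at a negligible cost in total variation.

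The paper proceeds as follows. Section \ref{sec:prelim} collects the geometric and algebraic tools. Section \ref{sec:wind} analyzes local windings and builds the random walk. Section \ref{sec:limit} proves the limit theorems, and Section \ref{sec:examples} applies them to word lengths and monodromy. Section \ref{sec:flag} treats Brownian braids on the flag manifold.

\section{Preliminaries}\label{sec:prelim}

Here we describe the obstacle, define the homotopy class of an open path, and construct local models near the obstacle. We then introduce the functions that measure homotopy classes. The letters $c,C$ denote positive constants that may change from line to line. Likewise $\eta\in(0,1)$ and $p>1$ denote exponents that may be decreased.

\subsection{Subanalytic sets of codimension two}

Let $M$ be a compact connected real analytic manifold without boundary, of dimension $d\ge2$, with a smooth Riemannian metric. Let $X$ be the Brownian motion on $M$, with generator $\frac12\Delta$. Let $Z\subset M$ be a closed subanalytic set of dimension $d-2$. Complex hypersurfaces are examples, and so are smooth links in $\mathbb S^3$ after a diffeomorphism. The set $\Omega=M\setminus Z$ is connected. We start $X$ from any law on $\Omega$, and it then stays in $\Omega$.

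Choose a closed subanalytic set $\Sigma\subset Z$, of dimension at most $d-3$, such that $Z\setminus\Sigma$ is an analytic submanifold of codimension two. Let $Z_1,Z_2,\dots$ be the finitely many components of $Z\setminus\Sigma$, and set
\[
v_j=\frac{\mathcal H^{d-2}(Z_j)}{\Vol(M)},\qquad\delta(x)=\operatorname{dist}(x,Z),\qquad\varrho(x)=\min(1,\operatorname{dist}(x,\Sigma)).
\]
Fix finitely many analytic charts, each defined near a closed Euclidean ball, such that the open balls of half the radius cover $M$. A \emph{segment} is a straight segment in one of these closed balls. We use three standard facts \cite{DM,YC}.
\begin{itemize}
\item[(S1)] A subanalytic subset of $M$ meets each segment in a uniformly bounded number of connected components.
\item[(S2)] If $A\subset M$ is closed and subanalytic of dimension at most $k$, then $A\cap B(x,t)$ is covered by $C(t/\eps)^k$ balls of radius $\eps$, for all $x$ and $0<\eps\le t$.
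\item[(S3)] (\L ojasiewicz inequality.) A bounded positive subanalytic function on $Z\setminus\Sigma$ that is locally bounded away from zero is at least $c\varrho^{N_0}$, for some $N_0\ge1$.
\end{itemize}
Applying (S2) to $\Sigma$ at scale $t$, and then to $Z$ at scale $\eps$, gives
\begin{equation}\label{eq:vol}
\Vol\{\delta\le\eps,\ \varrho\le t\}\le C\eps^2t,\qquad0<\eps\le t\le1.
\end{equation}
Let $M_j$ be the set of points that have a nearest point of $Z$ in $Z_j$. The tube formula on $\{\varrho>t\}$, together with \eqref{eq:vol} on $\{\varrho\le t\}$, shows that $v_j<\infty$ and
\begin{equation}\label{eq:tube}
\Vol(\{\delta\le\eps\}\cap M_j)\sim\pi\eps^2\,\mathcal H^{d-2}(Z_j),\qquad\eps\to0.
\end{equation}

\subsection{The homotopy class of a path}

Fix a subanalytic triangulation of $M$ in which $Z$ is a subcomplex \cite{Har}, and a point $o$ in an open $d$-simplex. The group $\Gamma=\pi_1(\Omega,o)$ is finitely generated. We write $|g|$ for the word length with respect to a fixed finite symmetric generating set. Let $\mu_j\in\Gamma$ be a \emph{meridian} of $Z_j$, that is, a small loop around $Z_j$ joined to $o$. It is unique up to conjugation and inversion.

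For each open simplex contained in $\Omega$, choose a path in $\Omega$ from $o$ to one of its points. Take the constant path for the simplex of $o$. Continuing inside the simplex gives a path $c_x$ from $o$ to each $x\in\Omega$. A path $\alpha$ in $\Omega$ from $x$ to $y$ then has a class $[\alpha]=c_x\alpha c_y^{-1}\in\Gamma$, which is multiplicative under concatenation. We set
\[
\gamma_{t,t'}=[X|_{[t,t']}],\qquad\gamma_t=\gamma_{0,t}.
\]
The law of $X_t$ has a uniformly bounded density for $t\ge1$. Any other measurable choice of the paths $c_x$ therefore changes $\gamma_t$ by tight factors, and does not affect our limits in distribution.

\begin{lemma}\label{lem:segment}
The classes of the segments contained in $\Omega$ have bounded word length.
\end{lemma}

\begin{proof}
By (S1), a segment splits into boundedly many arcs with the following property: one endpoint lies in an open simplex, and the rest of the arc lies in a single open simplex whose closure contains the first. The union of two such simplices is simply connected. So the class of the arc depends only on the pair of simplices and on the direction of travel.
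\end{proof}

The next lemma provides a scale at which $Z$ looks flat. Its main point is that $r^{-2}$ is better than integrable, whereas $\delta^{-2}$ is not integrable.

\begin{lemma}\label{lem:scale}
There is a $\frac12$-Lipschitz function $r:M\to[0,1]$, positive on $\Omega$, with $\int_Mr^{-2p}<\infty$ for some $p>1$, that has the following properties. For $x\in\Omega$, let $B_x$ be the closed ball of center $x$ and radius $r(x)$. Call $x$ \emph{near} if $\delta(x)\le2r(x)$, and \emph{far} otherwise.
\begin{itemize}
\item[(i)] The point $o$ is far. If $x$ is far, every path $\alpha$ in $B_x$ satisfies $|[\alpha]|\le C$.
\item[(ii)] If $x$ is near, there is an index $j$, called the \emph{type} of $x$, such that $B_x\subset M_j$ and $B_x$ meets no other $M_{j'}$. There is also a smooth map $F=F_1+iF_2:B_x\to\C$ such that, with $r=r(x)$,
\begin{gather*}
c\delta\le|F|\le C\delta,\qquad|F|=\delta\,(1+O(\delta/r)),\qquad|\nabla^2F|\le C/r,\\
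|\nabla F_1|^2=1+O(\delta/r),\qquad|\nabla F_2|^2=1+O(\delta/r),\qquad\langle\nabla F_1,\nabla F_2\rangle=O(\delta/r).
\end{gather*}
\item[(iii)] Let $x$ be near and of type $j$. Let $\alpha$ be a path in $B_x\setminus Z$ that starts at $x$, and along which $\arg F$ increases by $w$. Then $[\alpha]=a\mu_j^kb$, where $a$ depends only on $x$ and $|a|+|b|+|2\pi k-w|\le C$.
\end{itemize}
All constants are independent of $x$.
\end{lemma}

\begin{proof}
Let $z\in Z\setminus\Sigma$. Call $R\le1$ admissible for $z$ if one of the charts, composed with a Euclidean motion, gives coordinates $(u,y)\in\R^{d-2}\times\R^2$ centered at $z$ with the following properties. The cylinder $Q=\{|u|<R,\ |y|<R\}$ lies in the ball of the chart and misses $\Sigma$. Moreover $Z\cap Q$ is the graph $y=f(u)$ of a function with
\[
|Df|\le\tfrac14,\qquad|D^2f|\le R^{-1},\qquad|D^3f|\le R^{-2}.
\]
The admissible values form an interval. Its upper end is a subanalytic function of $z$, locally bounded away from zero. By (S3), every $R\le c_0\varrho(z)^{N_0}$ is admissible. Define
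\[
r=c_1\max(\delta,\varrho^{N_0}),
\]
with $c_1$ small. By \eqref{eq:vol}, $\Vol\{r\le c_1\eps\}\le C\eps^{2+1/N_0}$, which gives the integrability. For small $c_1$, the point $o$ is far and each $B_x$ is convex in one of the charts. Then (i) follows from Lemma \ref{lem:segment}.

If $x$ is near, then $r(x)=c_1\varrho(x)^{N_0}$, and a nearest point $z\in Z$ satisfies $\varrho(z)\ge\varrho(x)/2$. For small $c_1$ we may thus choose an admissible $R=Cr(x)$ such that $Q\supset B(z,10r(x))$. The connected set $Z\cap Q$ lies in a single $Z_j$, and it contains every point of $Z$ that is nearest to a point of $B_x$.

Let $F^0(u,y)=y-f(u)$, let $\mathsf G$ be the Gram matrix of the Riemannian gradients of its two components, and put $F=\mathsf G^{-1/2}F^0$. The matrices $\mathsf G^{\pm1}$ are bounded, $|D\mathsf G|\le C/R$ and $|D^2\mathsf G|\le C/R^2$. Hence $DF=\mathsf G^{-1/2}DF^0+O(|F^0|/R)$ and $|\nabla^2F|\le C/R$. On $B_x$, $|F^0|$ is comparable to $\delta$. Along $Z$, the differential of $F$ is an isometry on the normal plane, so Taylor's formula along a normal geodesic gives $|F|=\delta+O(\delta^2/r)$. This proves (ii).

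The map $F^0$ identifies $\pi_1(Q\setminus Z)$ with $\mathbb Z$, and the angle between $F$ and $F^0$ is less than $\pi/2$. A generator is given by a square in the plane $u=0$, inscribed in the circle $|y|=3R/4$. Each point $(u,y)\in Q\setminus Z$ can be joined to a fixed vertex of the square by boundedly many segments, with bounded winding of $F^0$. To do so, move $y$ along the ray issued from $f(u)$ until $|y|=3R/4$, then move $u$ to $0$, and then go around to the vertex.

By Lemma \ref{lem:segment}, the classes of these connecting paths and of the square lie in a fixed finite set. The class of the square is conjugate to $\mu_j^{\pm1}$, and by finiteness the conjugating element can be taken of bounded length. Replacing $F$ by $\bar F$ if necessary, we obtain (iii).
\end{proof}

\subsection{Subadditive functions}

A function $\ell:\Gamma\to\R$ is \emph{subadditive} if $\ell(gh)\le\ell(g)+\ell(h)$. It then satisfies
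\begin{equation}\label{eq:lip}
|\ell(agb)-\ell(g)|\le C(|a|+|b|).
\end{equation}
The limit $\tau(g)=\lim_{k\to+\infty}\ell(g^k)/k$ is finite and invariant under conjugation. The \emph{cancellation} between $g$ and $h$ is $\dd(g,h)=\ell(g)+\ell(h)-\ell(gh)$, and
\begin{equation}\label{eq:min}
0\le\dd(g,h)\le C(1+\min(|g|,|h|)).
\end{equation}

\begin{definition}\label{def:sep}
A subadditive function $\ell$ is \emph{separating} if there are constants $a_0,C_0>0$ and, for each large integer $m$, a probability measure $\mathbf Q_m$ on $\{s\in\Gamma:|s|\le C_0m\}$ such that for all $g,h\in\Gamma$,
\[
\mathbf Q_m\Big\{s:\ \ell(gsh)<\ell(g)+\ell(h)-e^{C_0m}-e^{-a_0m}(|g|+|h|)\Big\}\le e^{-a_0m}.
\]
\end{definition}

In words, a short random word inserted between $g$ and $h$ prevents most of the cancellation. Homomorphisms are separating, and so are quasimorphisms after a constant is added. The main examples are given in Section \ref{sec:examples}.

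\section{Local windings and the associated random walk}\label{sec:wind}

The purpose of this section is to replace $\gamma_t$ by a random walk on $\Gamma$ whose large steps are known precisely. We study the winding inside one ball, then over a unit of time, and finally over a regeneration cycle. We use the notation
\[
L(x)=1+\log^+\frac{r(x)}{\delta(x)},\qquad\chi_\eps(t)=\frac{\eps^2}{(t^2+\eps^2)^2}.
\]

\subsection{Winding inside a ball}

\begin{lemma}\label{lem:ball}
Let $X$ start at a near point $x$. Let $\zeta$ be the minimum of the exit time from $B_x$ and a given constant. Let $w_t$ be the increment of $\arg F(X)$ on $[0,t]$, and $w^*=\sup_{t\le\zeta}|w_t|$. The following hold uniformly in $x$ and in the constant.
\begin{itemize}
\item[(i)] $\PP(w^*>y)\le CL(x)/y$ for all $y>0$.
\item[(ii)] There are real numbers $G,G'$, with $|G|+|G'|\le CL(x)$, such that for $|u|\le1$,
\[
\big|\E e^{iuw_\zeta}-1+G|u|-iG'u\big|\le C|u|^{3/2}\big(L(x)^2+\E L(X_\zeta)^2\big).
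\]
\item[(iii)] The quantity $\E\int_0^\zeta\chi_\eps(\delta(X_t))\,dt$ is at most $CL(x)$, and it tends to $G$ as $\eps\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $r=r(x)$, and extend the metric complex bilinearly. Lemma \ref{lem:scale} gives
\begin{equation}\label{eq:logF}
|\Delta\log F|+|\langle\nabla\log F,\nabla\log F\rangle|\le\frac C{r\delta},\qquad\Delta|F|=\frac1{|F|}+O\Big(\frac1r\Big).
\end{equation}
Put $A=\int_0^\zeta(r\delta(X_t))^{-1}dt$. The mean exit time from $B_x$ is at most $Cr^2$. It\^o's formula for $|F|$ thus gives $\E A\le C$, for any starting point in $B_x\setminus Z$. The Markov property then gives $\E A^2\le C$.

Let $\xi_t=\log(|F(X_t)|/(Cr))$, with $C$ so large that $\xi_t\le0$, and let $\Xi_t=\xi_t+iw_t$. Note that $|\xi_t|\le CL(X_t)$. The local martingale $-\xi_t+\frac12\int_0^t\Delta\log|F|$ is bounded below by $-CA$, so it is a supermartingale. Therefore
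\begin{equation}\label{eq:xi}
\E|\xi_{\zeta'}|\le CL(x)\quad\text{for every stopping time }\zeta'\le\zeta.
\end{equation}
For $0<u\le1$ the process $e^{u\Xi}$ is bounded by $1$, and It\^o's formula yields
\begin{equation}\label{eq:ito}
\E e^{u\Xi_{\zeta'}}=e^{u\xi_0}+\frac u2\,\E\int_0^{\zeta'}e^{u\Xi_t}\big(\Delta\log F+u\langle\nabla\log F,\nabla\log F\rangle\big)(X_t)\,dt.
\end{equation}
Since $|e^{u\Xi}-e^{iuw}|\le u|\xi|$, it follows that $\E(1-\cos uw_{\zeta'})\le CuL(x)$. For $y\ge\pi$, take $u=\pi/y$ and stop when $|w|$ reaches $y$. This proves (i), the case $y<\pi$ being trivial.

By (i) and \eqref{eq:xi}, the variable $\Xi^*=\sup_{t\le\zeta}|\Xi_t|$ has tail at most $CL(x)/y$. So $V=\min(1,u(1+\Xi^*))$ satisfies $\E V^2\le CuL(x)$. We have $|e^{u\Xi_t}-1|\le2V$ and
\[
e^{u\Xi_\zeta}=e^{iuw_\zeta}+u\xi_\zeta+O(u|\xi_\zeta|V),\qquad e^{u\xi_0}=1+u\xi_0+O(u|\xi_0|V).
\]
Substituting in \eqref{eq:ito}, we obtain
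\[
\E e^{iuw_\zeta}=1-u\,\E\Big[\xi_\zeta-\xi_0-\frac12\int_0^\zeta\Delta\log F\,dt\Big]+O\Big(u\,\E\big[(|\xi_0|+|\xi_\zeta|+A)V\big]\Big).
\]
Call the first expectation on the right $G-iG'$. The Cauchy--Schwarz inequality gives (ii) for $u>0$, and complex conjugation gives it for $u<0$.

For (iii), the bound is clear when $\eps>r$, since then $\chi_\eps\le r^{-2}$. For $\eps\le r$, Lemma \ref{lem:scale}(ii) gives
\[
\tfrac14\Delta\log(|F|^2+\eps^2)=\chi_\eps(|F|)+O\big((r\delta)^{-1}\big)=\chi_\eps(\delta)+e_\eps,\qquad|e_\eps|\le\frac C{r\delta}.
\]
Off $Z$, the function $e_\eps$ converges pointwise to $\frac12\Delta\log|F|$. We apply It\^o's formula to the smooth function $\frac12\log(|F|^2+\eps^2)$, and conclude by \eqref{eq:xi} and dominated convergence.
\end{proof}

\subsection{Windings over a unit of time}

In this subsection $X$ is stationary. Let $T_0=0$, and let $T_{i+1}$ be the minimum of $1$ and the first exit time from $B_{X_{T_i}}$ after $T_i$. This cuts $X|_{[0,1]}$ into $N$ \emph{pieces}, indexed by the $i$ with $T_i<1$. A piece is called near, far, or of type $j$ according to its starting point. For a near piece, let $w_i$ and $w_i^*$ be the variables $w_\zeta$ and $w^*$ of Lemma \ref{lem:ball}. For a far piece set $w_i=w_i^*=0$. Put
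\[
L_i=L(X_{T_i}),\qquad K=\sum_{i<N}L_i^2\ \ge\ N.
\]

\begin{lemma}\label{lem:K}
We have $\E K^p<\infty$ for some $p>1$, and $\E L(X_1)^2<\infty$.
\end{lemma}

\begin{proof}
Starting from $x$, the exit time from $B_x$ exceeds $cr(x)^2$ with probability at least $\frac12$. On that event, the integral of $r(X_t)^{-2}$ up to the exit time exceeds a fixed positive constant. Comparison with a binomial variable gives
\[
\PP(N>n)\le\PP\Big(\int_0^1r(X_t)^{-2}dt\ge cn\Big)+e^{-cn}\le Cn^{-p}.
\]
The last step uses Jensen's inequality, stationarity and Lemma \ref{lem:scale}.

The exit distribution of $B_x$ from its center has density at most $Cr(x)^{1-d}$ with respect to the surface measure. This is the usual Poisson kernel bound, and it is uniform because the rescaled metrics are bounded in every $C^k$ norm. By (S2), the part of $\partial B_x$ where $\delta<\eps r(x)$ is covered by $C\eps^{2-d}$ balls of radius $2\eps r(x)$. So it has probability at most $C\eps$.

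Hence $\PP(i<N,\ L_i>y)\le Ce^{-y}$ for $i\ge1$. The same bound holds for $L(X_0)$ and $L(X_1)$ by \eqref{eq:vol}. Finally, for large $y$,
\[
\PP(K>y)\le\PP(N>y/\log^4y)+Cy\,e^{-\log^2y},
\]
and the claim follows after decreasing $p$.
\end{proof}

Let $\nu_j(I)$ be the expected number of pieces of type $j$ with $w_i\in I$. This defines a finite measure on $\R$.

\begin{prop}\label{prop:tail}
As $y\to\infty$, both $\nu_j((y,\infty))$ and $\nu_j((-\infty,-y))$ are equal to $v_j/y+O(y^{-6/5})$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:ball} conditionally at each $T_i$, and sum over the pieces of type $j$. By Lemma \ref{lem:K}, there are constants $G_j,G_j'$ such that
\[
\int(e^{iuw}-1)\,\nu_j(dw)=-G_j|u|+iG_j'u+O(|u|^{3/2}).
\]
By part (iii) of Lemma \ref{lem:ball} and dominated convergence, $G_j$ is the limit of the expected integral of $\chi_\eps(\delta(X_t))$ over the pieces of type $j$. During a near piece, $X_t\in M_j$ if and only if the type is $j$. During a far piece, $\chi_\eps(\delta(X_t))\le Cr(X_t)^{-2}$, so the far pieces contribute $o(1)$ as $\eps\to0$. Stationarity and \eqref{eq:tube} now give
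\[
G_j=\lim_{\eps\to0}\frac1{\Vol(M)}\int_{M_j}\chi_\eps(\delta)=v_j\int_0^\infty2\pi t\,\chi_1(t)\,dt=\pi v_j.
\]

Subtract from $\nu_j$ the Cauchy law with center $G_j'$ and parameter $\pi v_j$, and then a multiple of the Dirac mass at $0$. This gives a finite signed measure $\nu'$ of total mass zero, with $|\widehat{\nu'}(u)|\le C|u|^{3/2}$ for all $u$. Let $f$ be a smooth step function that rises from $0$ to $1$ on an interval of length $h$, obtained by translating and dilating a fixed one. Fourier inversion gives
\[
\Big|\int f\,d\nu'\Big|\le C\int_\R|u|^{1/2}(1+h|u|)^{-2}du\le Ch^{-3/2}.
\]
Place the step first on $[y-h,y]$ and then on $[y,y+h]$. The Cauchy law has tail $v_j/y+O(y^{-2})$, so the total error is $O(h^{-3/2}+hy^{-2})$. We take $h=y^{4/5}$. The left tail is treated in the same way.
\end{proof}

\subsection{Regeneration}

We use Nummelin's splitting \cite{Num}. Let $D'\Subset D$ be small balls around $o$, contained in the simplex of $o$ and consisting of far points. Let $q$ be the Dirichlet heat kernel of $D$ at time $1$, and let $q_0=\inf_{D'\times D'}q>0$.

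Suppose that $X$ stays in $D$ during $[n,n+1]$ and that $X_n,X_{n+1}\in D'$. We then declare a \emph{success} at time $n+1$ with probability $q_0/q(X_n,X_{n+1})$, using independent randomness. Given the past up to time $n$, the probability of a success with $X_{n+1}\in dy$ is $q_0\one_{D'}(X_n)\one_{D'}(y)\,dy$.

Let $1\le S_0<S_1<\cdots$ be the success times. The position $X_{S_n}$ is uniform on $D'$. It is independent of $S_n$, of the earlier success times, and of the path up to time $S_n-1$. The paths on the intervals $[S_{n-1},S_n-1]$, $n\ge1$, are therefore independent and identically distributed. Since $\gamma_t$ is constant on $[S_n-1,S_n]$, so are the pairs
\[
(S_n-S_{n-1},\ g_n),\qquad g_n:=\gamma_{S_{n-1},S_n}.
\]
The heat kernel of $M$ at time $1$ is bounded below, so $T=S_1-S_0$ has an exponential moment. We write $\bar T=\E T$. By the support theorem, $g_1$ takes every value in $\Gamma$ with positive probability.

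The measure $\E\sum_{S_0\le n<S_1}\one_{\{X_n\in\cdot\}}$ is invariant under the heat kernel at time $1$. It is thus $\bar T$ times the normalized volume. By the Markov property, for every nonnegative path functional $\Phi$,
\begin{equation}\label{eq:kac}
\E\sum_{S_0\le n<S_1}\Phi(X|_{[n,n+1]})=\bar T\,\E_{\mathrm{stat}}\Phi(X|_{[0,1]}),
\end{equation}
where $\E_{\mathrm{stat}}$ refers to the stationary process.

\begin{prop}\label{prop:cycle}
There are random variables $J$, $k\in\mathbb Z$, $k^*\ge0$, $\mathcal E\ge0$ and $a\in\Gamma$, determined by the path on $[S_0,S_1-1]$, with the following properties.
\begin{itemize}
\item[(i)] We have $|a|\le\mathcal E$. Each $\gamma_{S_0,t}$ with $S_0\le t\le S_1$ can be written $a\mu_J^{k'}b$, with $|k'|\le k^*$ and $|b|\le\mathcal E$. For $t=S_1$ one can take $k'=k$.
\item[(ii)] For some $\eta>0$, as $y\to\infty$,
\[
\PP(\mathcal E>y)=O(y^{-1-\eta}),\qquad\PP(k^*>y)=O(y^{-1}),\qquad\PP(J=j,\ \pm k>y)=\frac{\bar Tv_j}{2\pi y}+O(y^{-1-\eta}).
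\]
\end{itemize}
\end{prop}

\begin{proof}
Cut each unit interval of $[S_0,S_1]$ into pieces as above, and number the pieces in order. In this proof $K$ is the sum of the $L_i^2$ over the whole cycle. By \eqref{eq:kac},
\[
\PP(K>y)\le\PP(T>\log^2y)+\bar T\,\PP_{\mathrm{stat}}(K>y/\log^2y),
\]
so $\E K^p<\infty$ for some $p>1$. The pieces in $[S_1-1,S_1]$ are far, and their classes are trivial.

Select a near piece with the largest $w_i^*$. Let $J$ be its type, let $k$ be its exponent in Lemma \ref{lem:scale}(iii), and let $k^*=C(1+\max_iw_i^*)$. If there is no near piece, take $J=1$ and $k=0$. Let $\mathcal R=\sum_iw_i^*-\max_iw_i^*$. By Lemma \ref{lem:scale}, (i) holds with $\mathcal E=C(1+N'+\mathcal R)$, where $N'\le K$ is the number of pieces in $[S_0,S_1-1]$.

Given the past at the start of piece $i$, Lemma \ref{lem:ball}(i) bounds the probability of $\{w_i^*>y\}$ by $CL_i/y$. Let $\mathcal N_y$ be the number of pieces with $w_i^*>y$. Then $\PP(\mathcal N_y\ge1)\le C/y$, which gives the bound on $k^*$. Counting the pieces with $w^*_i>y$ that come after the first such piece, and using H\"older's inequality, we get
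\begin{equation}\label{eq:two}
\E(\mathcal N_y-1)^+\le\frac Cy\,\E[K;\ \mathcal N_y\ge1]\le Cy^{-2+1/p}.
\end{equation}
By \eqref{eq:kac}, the expected number of pieces of type $j$ with $w_i>y$ is $\bar T\nu_j((y,\infty))$. The pieces that are not selected contribute at most \eqref{eq:two} to this number. The same holds for $w_i<-y$. Proposition \ref{prop:tail} therefore gives the tails of $k$.

It remains to bound $\mathcal R$. Let $y$ be large and $y'=y^{1-\eta}$, with $\eta$ so small that $(1-\eta)(2-1/p)\ge1+\eta$ and $1+\eta<p$. On $\{\mathcal N_{y'}\le1\}$ we have $\mathcal R\le\sum_iw_i^*\one_{\{w_i^*\le y'\}}$. The compensator of this sum is at most $CK\log y$. Its martingale part has second moment at most $Cy'\E K$. Hence
\[
\PP(\mathcal R>y)\le C(y')^{-2+1/p}+\PP(CK\log y>y/2)+Cy'y^{-2}=O(y^{-1-\eta}).\qedhere
\]
\end{proof}

We write $J_n,k_n,k_n^*,\mathcal E_n,a_n$ for these variables in the cycle $[S_{n-1},S_n]$. They form an independent and identically distributed sequence. We also set
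\[
W_n=g_1\cdots g_n,\qquad H_n=\sup_{S_{n-1}\le t\le S_n}|\gamma_{S_{n-1},t}|.
\]
Since $\PP(H_1>y)\le C/y$, truncation at $y$ and Markov's inequality give
\begin{equation}\label{eq:sum}
\PP(H_1+\dots+H_n>y)\le Cn\frac{\log y}y,\qquad y\ge2.
\end{equation}

\section{Cancellations and limit theorems}\label{sec:limit}

We now compare $\ell(W_n)$ with $\ell(g_1)+\dots+\ell(g_n)$. For separating $\ell$ the difference obeys a strong law of large numbers. The limit theorems then follow from the theory of sums of independent variables.

\subsection{Cancellations along the random walk}

\begin{lemma}\label{lem:plant}
Let $\ell$ be separating. There is $\eta>0$ such that, for all large $n$ and all $h\in\Gamma$ with $|h|\le n^{1+\eta}$,
\[
\PP\big(\dd(W_n,h)>n^{1-\eta}\big)\le n^{-\eta}.
\]
\end{lemma}

\begin{proof}
Let $p_0>0$ be the least probability that $g_1$ equals a given generator or the identity. Put $m=\lfloor c_2\log n\rfloor$ and $l=\lceil C_0m\rceil$. Choose $c_2>0$ so small that $p_0^{-l}$ and $e^{C_0m}$ are at most $n^{1/4}$ for large $n$. Write each element of the support of $\mathbf Q_m$ as a fixed word of exactly $l$ letters, each a generator or the identity.

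Among the last steps of $W_n$, take $n'=\lfloor\sqrt n\rfloor$ consecutive blocks of $l$ steps. Choose one block uniformly at random and replace it by an independent word of law $\mathbf Q_m$. The new law of $(g_1,\dots,g_n)$ has a density with respect to the old one. This density is the average of $n'$ independent variables, each with mean $1$ and second moment at most $p_0^{-l}$. The two laws are thus at total variation distance at most $(p_0^{-l}/n')^{1/2}\le Cn^{-1/8}$. We may therefore work under the new law.

Now $W_n=gsg'$, where $s$ has law $\mathbf Q_m$ and is independent of $(g,g')$. The element $g$ is a product of at most $n$ original steps, and $g'$ is a product of at most $n'l$ of them. Apply Definition \ref{def:sep} to the pair $(g,g'h)$, and use \eqref{eq:lip}. Outside an event of probability $Cn^{-a_0c_2}$,
\[
\dd(W_n,h)\le C(|s|+|g'|)+n^{1/4}+Cn^{-a_0c_2}(|g|+|g'|+|h|).
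\]
Let $\eta=\frac15\min(a_0c_2,\frac18)$. By \eqref{eq:sum}, we have $|g'|\le n^{3/4}$ and $|g|\le n^{1+2\eta}$ outside an event of probability $Cn^{-2\eta}\log n$. The right-hand side is then at most $Cn^{1-3\eta}$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:defect}
For every subadditive $\ell$, there is a constant $\beta_0\in[0,\infty]$ such that, almost surely,
\[
\frac1n\Big(\sum_{i=1}^n\ell(g_i)-\ell(W_n)\Big)\longrightarrow\beta_0.
\]
If $\ell$ is separating, then $\beta_0<\infty$.
\end{prop}

\begin{proof}
Let $\mathcal D_n$ be the quantity in parentheses. It is nonnegative and superadditive, and $\mathcal D_1=0$. Kingman's theorem \cite{Kin} gives the convergence, with $\beta_0=\lim_n\E\mathcal D_n/n$.

Let $W_n'$ be an independent copy of $W_n$, and let $\dd_n=\dd(W_n,W_n')$. Then $\E\mathcal D_{2n}=2\E\mathcal D_n+\E\dd_n$. By \eqref{eq:min}, \eqref{eq:sum} and independence,
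\[
\PP(\dd_n>y)\le C\Big(\frac{n\log y}y\Big)^2,\qquad y\ge2.
\]
In particular $\E\dd_n<\infty$. If $\ell$ is separating, Lemma \ref{lem:plant} and \eqref{eq:sum} also give $\PP(\dd_n>n^{1-\eta})\le Cn^{-\eta}\log n$. We use this second bound for $n^{1-\eta}\le y\le n^{1+\eta/2}$, and the first one for larger $y$. This gives $\E\dd_n\le Cn^{1-\eta/2}\log^2n$ for large $n$. Therefore
\[
\beta_0=\sum_{i\ge0}2^{-i-1}\E\dd_{2^i}<\infty.\qedhere
\]
\end{proof}

\subsection{The stable limit theorem}

Let $\mathcal S$ be the totally skewed $1$-stable L\'evy process normalized by
\[
\E e^{iz\mathcal S(u)}=e^{u\psi(z)},\qquad\psi(z)=\int_0^\infty\big(e^{izx}-1-izx\one_{\{x\le1\}}\big)\frac{dx}{x^2}.
\]
Let $\mathcal S_j^\pm$ be independent copies of $\mathcal S$. For a vector $\ell=(\ell_1,\dots,\ell_{n_0})$ of subadditive functions, define $\tau$ and the constant $\Lambda$ of \eqref{eq:Lambda} coordinatewise, and set
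\[
b(t)=\sum_j\frac{v_j}{2\pi}\sum_{0<|k|\le t}\frac{\ell(\mu_j^k)}{k^2}.
\]
Then $b(t)=\Lambda\log t+o(\log t)$. If $\ell(\mu_j^{\pm k})=k\tau(\mu_j^{\pm1})+O(\log k)$ for all $j$, then $b(t)-\Lambda\log t$ converges.

\begin{theorem}\label{thm:main}
Let $\ell=(\ell_1,\dots,\ell_{n_0})$ be a vector of separating functions on $\pi_1(M\setminus Z)$. There is $\beta\in\R^{n_0}$, independent of the initial law, such that as $t\to+\infty$,
\[
\Big(\frac{\ell(\gamma_{ut})}t-u\big(b(t)+\beta\big)\Big)_{u\ge0}\longrightarrow\Big(\sum_j\Big[\tau(\mu_j)\,\mathcal S_j^+\Big(\frac{v_ju}{2\pi}\Big)+\tau(\mu_j^{-1})\,\mathcal S_j^-\Big(\frac{v_ju}{2\pi}\Big)\Big]\Big)_{u\ge0}
\]
in the sense of finite-dimensional distributions. In particular, $\ell(\gamma_t)/(t\log t)\to\Lambda$ in probability.

For an arbitrary real subadditive function $\ell$, either the same conclusion holds, or $\ell(\gamma_t)/t-b(t)\to-\infty$ in probability.
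\end{theorem}

\begin{proof}
Let $Y_i=\ell(\mu_{J_i}^{k_i})$. By Proposition \ref{prop:cycle} and \eqref{eq:lip}, $|\ell(g_i)-Y_i|\le C\mathcal E_i$, which is integrable. By Proposition \ref{prop:defect} and the law of large numbers, there is a constant $\beta_1$ such that
\begin{equation}\label{eq:approx}
\ell(W_n)=Y_1+\dots+Y_n+\beta_1n+o(n)\qquad\text{almost surely}.
\end{equation}

Next we study the sums of the $Y_i$. On compact subsets of $(0,\infty)$, the measure $t\,\PP(J_1=j,\ \pm k_1/t\in dx)$ converges to $\bar Tv_j\,dx/(2\pi x^2)$. Also $\ell(\mu_j^{\pm k})=k\tau(\mu_j^{\pm1})+o(k)$. Hence, for $z\in\R^{n_0}$,
\[
t\,\E\Big[e^{iz\cdot Y_1/t}-1-\frac{iz\cdot Y_1}t\one_{\{|k_1|\le t\}}\Big]\longrightarrow\bar T\sum_{j,\pm}\frac{v_j}{2\pi}\,\psi\big(z\cdot\tau(\mu_j^{\pm1})\big).
\]
Indeed, the regions $|k_1|\le\eps t$ and $|k_1|\ge t/\eps$ contribute $O(\eps)$.

The tails of the law of $(J_1,k_1)$ differ from those of the weights $\bar Tv_j/(2\pi k^2)$ by $O(|k|^{-1-\eta})$. The sequence $k\mapsto\ell(\mu_j^k)$ has bounded increments. Summation by parts thus shows that $\E[Y_1;|k_1|\le t]-\bar Tb(t)$ converges.

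Put $n(u,t)=\lfloor ut/\bar T\rfloor$. The last two facts and the independence of increments show that $t^{-1}\sum_{i\le n(u,t)}Y_i-ub(t)$ converges to the stated process plus a linear drift. By \eqref{eq:approx}, the same is true of $\ell(W_{n(u,t)})/t-ub(t)$.

Finally we return to continuous time. By the central limit theorem for $S_n$, with probability tending to one, the cycle containing the time $ut$ has an index within $t^{2/3}$ of $n(u,t)$. On this event, \eqref{eq:lip} bounds $|\ell(\gamma_{ut})-\ell(W_{n(u,t)})|$ by $C|\gamma_{S_0}|$ plus $C$ times the sum of the $H_i$ over this window of indices. By \eqref{eq:sum}, this is $o(t)$ in probability.

The separating property was used only to know that $\beta_0<\infty$. If $\beta_0=\infty$, the same argument gives the second alternative.
\end{proof}

\begin{remark}
Some hypothesis on $\ell$ is necessary. If $\Gamma=\mathbb Z$ is generated by a meridian and $\ell$ is the absolute value, then $\ell(\gamma_t)$ is of order $t$, and the second alternative occurs. We do not have an explicit formula for the drift $\beta$ in general.
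\end{remark}

\subsection{Almost sure behavior}

\begin{theorem}\label{thm:as}
Let $\ell\ge0$ be separating, with $\Lambda>0$. Let $\varphi>0$ be a function such that $\varphi(t)/t$ is nondecreasing. Then, almost surely,
\[
\liminf_{t\to+\infty}\frac{\ell(\gamma_t)}{t\log t}=\Lambda,\qquad\limsup_{t\to+\infty}\frac{\ell(\gamma_t)}{\varphi(t)}=
\begin{cases}0&\text{if }\int^\infty dt/\varphi(t)<\infty,\\ \infty&\text{otherwise}.\end{cases}
\]
\end{theorem}

\begin{proof}
Proposition \ref{prop:cycle} gives $\PP(\ell(g_1)>y)\sim\bar T\Lambda/y$. So $\sum_{i\le n}\min(\ell(g_i),n)$ has mean equivalent to $\bar T\Lambda n\log n$, and variance $O(n^2)$. Apply Chebyshev's inequality and the Borel--Cantelli lemma along geometric sequences with ratio close to $1$, and use the monotonicity of these sums in $n$. Together with Proposition \ref{prop:defect}, this gives
\[
\liminf_n\frac{\ell(W_n)}{n\log n}\ge\bar T\Lambda\qquad\text{almost surely}.
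\]

We must also control the times between regenerations. Let $\eta$ be as in Lemma \ref{lem:plant}. Almost surely, $\mathcal E_{n+1}\le n$ and $k_{n+1}^*\le n^{1+\eta/2}$ for all large $n$. Let $h=\gamma_{S_n,t}$ with $S_n\le t\le S_{n+1}$. If $k_{n+1}^*\le n$, then $|h|\le Cn$. Otherwise $h=h'b$, where $|b|\le Cn$ and $h'$ is one of the elements
\[
a_{n+1}\,\mu_{J_{n+1}}^{ni},\qquad i\in\mathbb Z,\quad|i|\le n^{\eta/2}.
\]
These elements have length at most $n^{1+\eta}$, and the data of cycle $n+1$ are independent of $W_n$. Consider the event that $\mathcal E_{n+1}\le n<k_{n+1}^*$ and that $\dd(W_n,h')>n$ for one of these elements. By Lemma \ref{lem:plant}, its probability is at most $Cn^{-1}n^{\eta/2}n^{-\eta}$, which is summable.

Since $\ell\ge0$, it follows that for all large $n$ we have $\ell(W_nh)\ge\ell(W_n)-Cn$ throughout the cycle. As $S_n\sim\bar Tn$, the lower limit in the theorem is at least $\Lambda$. It is at most $\Lambda$ by the convergence in probability.

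If the integral converges, then $\sum_n\PP(H_1>\varphi(n))<\infty$. Since $\E H_1=\infty$, Feller's theorem \cite{Fel} gives $H_1+\dots+H_n=o(\varphi(n))$ almost surely. As $S_n\ge n+1$, we get $\ell(\gamma_t)=o(\varphi(t))$. If the integral diverges, the second Borel--Cantelli lemma gives $\limsup_n\ell(g_n)/\varphi(2\bar Tn)=\infty$. We conclude because $\ell(W_n)\ge\ell(g_n)-O(n)$ by Proposition \ref{prop:defect}, and $S_n\le2\bar Tn$ for large $n$.
\end{proof}

\section{Word lengths and monodromy}\label{sec:examples}

This section shows that the natural ways of measuring a homotopy class are separating. We begin with distances, for which we use a contraction property of the kind introduced by Masur and Minsky \cite{MM1}. We then turn to linear representations.

\subsection{Word lengths}

\begin{lemma}\label{lem:contract}
Let $\Gamma$ act by isometries on a geodesic metric space $(\mathcal Y,d)$, and let $y_0\in\mathcal Y$. Let $\FF\subset\Gamma$ be a free subgroup of finite rank at least two, with tree metric $d_\FF$. Suppose that there are an $\FF$-equivariant map $\Pi:\mathcal Y\to\FF$ and a constant $B_0$ such that
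\begin{equation}\label{eq:contract}
d_\FF(\Pi x,\Pi x')>B_0\quad\Longrightarrow\quad d(x,\Pi(x)y_0)+d_\FF(\Pi x,\Pi x')\le C\,d(x,x')+C.
\end{equation}
Then $\ell(g)=d(y_0,gy_0)$ is separating.
\end{lemma}

\begin{proof}
Fix $B\ge\max(1,B_0,2C)$. Then \eqref{eq:contract} implies
\begin{equation}\label{eq:contract2}
d(x,x')\le1+d(x,\Pi(x)y_0)/B\quad\Longrightarrow\quad d_\FF(\Pi x,\Pi x')\le B.
\end{equation}
Let $\mathbf Q_m$ be uniform on the reduced words of length $m$ in $\FF$. Given such a word $s$, project $\Pi x$ to the segment $[e,s]$ of the tree, and let $P(x)\in[0,m]$ be the distance from $e$ to this projection. Choose $C_1$ such that $d(y_0,fy_0)\le C_1m$ for all $f\in\FF$ within distance $B$ of $[e,s]$.

We claim that the values of $P$ at the two ends of a path differ by at most $B_1=B(4B+1)$, if the path has length at most $R$ and stays at distance at least $R/4+C_1m$ from $y_0$. To see this, move along the path in steps, and let $x$ be the current point.
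\begin{itemize}
\item If $d(x,\Pi(x)y_0)\ge R/4$, advance by $R/(4B)$. By \eqref{eq:contract2}, $P$ changes by at most $B$. There are at most $4B+1$ such steps.
\item Otherwise $d(y_0,\Pi(x)y_0)>C_1m$, so $\Pi x$ is farther than $B$ from $[e,s]$. Advance by $1$. By \eqref{eq:contract2}, $P$ does not change.
\end{itemize}
This proves the claim.

Given $g,h\in\Gamma$, let $x=g^{-1}y_0$ and $x'=shy_0$. Then $P(x)$ is the length of the common prefix of $s$ and $\Pi x$. By equivariance, $m-P(x')$ is the length of the common prefix of $s^{-1}$ and $\Pi(hy_0)$. So $P(x')-P(x)\ge m/3$ outside a set of $\mathbf Q_m$-measure $2\cdot3^{-m/3}$.

Assume this inequality, and take a geodesic from $x$ to $x'$. Its length is $R=\ell(gsh)$. By the claim, it meets the closed ball of center $y_0$ and radius $R/4+C_1m$. Keep the part between its first and last points in that ball. This part has length at most $R/2+2C_1m$, and the increment of $P$ has decreased by at most $2B_1$.

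We can perform this operation $i=\lfloor m/(7B_1)\rfloor$ times. It yields a point of the original geodesic within $2^{-i}R+2C_1m$ of $y_0$. By the triangle inequality,
\[
\ell(gsh)\ge\ell(g)+\ell(h)-\ell(s)-2^{1-i}R-4C_1m.
\]
Since $R\le C(|g|+|h|+m)$, Definition \ref{def:sep} holds.
\end{proof}

\begin{theorem}\label{thm:words}
The following functions on $\Gamma$ are separating, so Theorem \ref{thm:main} applies to them, as does Theorem \ref{thm:as} when $\Lambda>0$.
\begin{itemize}
\item[(i)] The displacement of a point, for an isometric action of $\Gamma$ on a geodesic Gromov hyperbolic space with two independent loxodromic elements.
\item[(ii)] Any word length on a quotient of $\Gamma$ that is hyperbolic relative to proper subgroups and is not virtually cyclic.
\item[(iii)] Any word length on the mapping class group of an orientable surface of finite type, pulled back by a homomorphism whose image contains two independent pseudo-Anosov elements.
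\end{itemize}
\end{theorem}

\begin{proof}
A free subgroup of the image of $\Gamma$ lifts to $\Gamma$. So it suffices to verify \eqref{eq:contract} in the image. In (ii) and (iii), $\mathcal Y$ is the Cayley graph.

In case (i), high powers of the two loxodromic elements generate a free group $\FF$ whose orbit map is a quasi-isometric embedding. In case (ii), a virtually free non-elementary subgroup can be added to the peripheral structure \cite{MOY}. It is undistorted, and we let $\FF$ be a free subgroup of finite index in it. In both cases let $\Pi$ be an equivariant nearest point projection to $\FF y_0$. If $d_\FF(\Pi x,\Pi x')$ is large, every geodesic from $x$ to $x'$ passes uniformly close to $\Pi(x)y_0$ and to $\Pi(x')y_0$. This is standard in case (i), and it is proved for peripheral subgroups in \cite{Sis}. It implies \eqref{eq:contract}.

In case (iii) we follow the contraction argument of \cite{Beh,DR}. The curve graph $\mathcal C$ is hyperbolic, and pseudo-Anosov elements act loxodromically on it \cite{MM1}. Choose $\FF$ as in (i) for this action, and define $\Pi$ by nearest point projection in $\mathcal C$. Suppose that $d_\FF(\Pi x,\Pi x')>B_0$, with $B_0$ large. By hyperbolicity,
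\[
d_{\mathcal C}(x,x')\ge d_{\mathcal C}(x,\Pi x)+c\,d_\FF(\Pi x,\Pi x')-C.
\]
Let $f\in\FF$ lie on $[\Pi x,\Pi x']$, at distance $\lfloor B_0/2\rfloor$ from $\Pi x$. The geodesics $[x,\Pi x]$ and $[f,x']$ of $\mathcal C$ are then far apart. By the bounded geodesic image theorem \cite{MM2}, for each proper subsurface $V$, one of the projection distances $d_V(x,\Pi x)$ and $d_V(f,x')$ is uniformly bounded. The distance $d_V(\Pi x,f)$ is bounded as well, because the word distance from $\Pi x$ to $f$ is bounded.

Hence $d_V(x,x')\ge d_V(x,\Pi x)-C$ whenever $d_V(x,\Pi x)$ exceeds a fixed threshold. The distance formula of \cite{MM2} says that the word distance is comparable, up to an additive constant, to the sum of the projection distances above any sufficiently large threshold. So $d(x,\Pi x)\le Cd(x,x')+C$. Since also $d_{\mathcal C}(x,x')\le Cd(x,x')+C$, we obtain \eqref{eq:contract}.
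\end{proof}

\begin{corollary}\label{cor:knot}
Let $Z$ be a smooth hyperbolic knot in $\mathbb S^3$, equipped with any Riemannian metric. Let $\ell$ be the word length of the knot group in Wirtinger generators, and let $\Lambda=\mathrm{length}(Z)/(\pi\Vol(\mathbb S^3))$. Then, for some constant $\beta$, in distribution,
\[
\frac{\ell(\gamma_t)-\Lambda t\log t}t\longrightarrow\mathcal S(\Lambda)+\beta.
\]
\end{corollary}

\begin{proof}
The knot group is hyperbolic relative to its cusp subgroup. Take for $\mu$ one of the generators. All generators map to $\pm1$ in the abelianization, so $\ell(\mu^k)=|k|$. Theorems \ref{thm:main} and \ref{thm:words} give the result.
\end{proof}

The same law holds on a thrice punctured sphere, for the word length in the free basis $\mu_1,\mu_2$. The stable lengths of the three meridians are $1$, $1$ and $2$, so $\Lambda=4/(\pi\Vol(M))$. This is the situation studied in \cite{Gru}.

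\subsection{Monodromy of flat bundles}

Let $\mathbf G$ be the group of real points of a connected reductive real algebraic group. Let $\kappa$ and $\lambda$ be its Cartan and Jordan projections, with values in a Cartan subspace $\mathfrak a$. For $\mathrm{SL}_n$, they are the decreasing lists of the logarithms of the singular values and of the moduli of the eigenvalues.

\begin{theorem}\label{thm:monodromy}
Let $\rho:\Gamma\to\mathbf G$ be a homomorphism with Zariski dense image. Put $\lambda_j^\pm=\lambda(\rho(\mu_j)^{\pm1})$ and $\Lambda=\frac1{2\pi}\sum_jv_j(\lambda_j^++\lambda_j^-)$. Then, for some $\beta\in\mathfrak a$, in distribution,
\[
\frac{\kappa(\rho(\gamma_t))-\Lambda t\log t}t\longrightarrow\beta+\sum_{j,\pm}\lambda_j^\pm\,\mathcal S_j^\pm\Big(\frac{v_j}{2\pi}\Big).
\]
\end{theorem}

\begin{proof}
There are finitely many irreducible proximal representations $\rho_i$ of $\mathbf G$, whose highest restricted weights $\omega_i$ span $\mathfrak a^*$, and Euclidean norms such that $\log\|\rho_i(g)\|=\omega_i(\kappa(g))$. The logarithm of the spectral radius of $\rho_i(g)$ is $\omega_i(\lambda(g))$. The restriction of $\rho_i$ to a Zariski dense subgroup is strongly irreducible and proximal. These facts are in \cite[Chapters 6 and 8]{BQ}.

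Write $\tilde\rho=\rho_i\circ\rho$ and $\ell_i=\log\|\tilde\rho\|$. We show that $\ell_i$ is separating. Let $\mathbf Q_m$ be the law at time $m$ of the simple random walk on $\Gamma$. The large deviation estimate \cite[Lemma 14.11]{BQ} applies to strongly irreducible proximal walks with an exponential moment. It gives $c>0$ such that, for large $m$, all unit vectors $v$ and all unit linear forms $f$,
\[
\mathbf Q_m\big\{s:\ |f(\tilde\rho(s)v)|<e^{-m}\|\tilde\rho(s)v\|\big\}\le e^{-cm}.
\]
Given $g$ and $h$, the singular value decomposition provides such $f$ and $v$ with
\[
\|\tilde\rho(gsh)\|\ge\|\tilde\rho(g)\|\,\|\tilde\rho(h)\|\,|f(\tilde\rho(s)v)|\qquad\text{for all }s.
\]
Since $\|\tilde\rho(s)v\|\ge e^{-Cm}$, we have $\ell_i(gsh)\ge\ell_i(g)+\ell_i(h)-Cm$ outside a set of measure $e^{-cm}$. So $\ell_i$ is separating.

By the Jordan normal form, $\ell_i(\mu_j^{\pm k})=k\,\omega_i(\lambda_j^\pm)+O(\log k)$. We conclude by applying Theorem \ref{thm:main} to the vector $(\ell_i)$.
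\end{proof}

\begin{remark}
Suppose that $\mathbf G$ is $\mathrm{SL}_n(\R)$, or $\mathrm{SL}_n(\C)$ viewed as a real group. Let $z_{j,1},\dots,z_{j,n}$ be the eigenvalues of $\rho(\mu_j)$, by decreasing modulus. The logarithm of the $i$-th singular value of $\rho(\gamma_t)$, divided by $t\log t$, converges in probability to
\[
\frac1{2\pi}\sum_jv_j\log\frac{|z_{j,i}|}{|z_{j,n+1-i}|}.
\]
If all these eigenvalues have modulus one, the stable term vanishes and $\beta$ is the ordinary Lyapunov spectrum. That regime is studied on K\"ahler manifolds in \cite{DD}.
\end{remark}

\section{Brownian braids on the complex full flag manifold}\label{sec:flag}

We end by returning to the setting of \cite{BDKW}. Let $n\ge4$, and let $U(t)$ be the Brownian motion on $\mathbf U(n)$ for the metric $-\frac12\operatorname{tr}(A_1A_2)$. Its projection to $\mathbf U(n)/\mathbf U(1)^n$ is the Brownian motion on the full flag manifold, with affine coordinates $w_{kj}=U_{kj}/U_{nj}$. The stochastic areas are
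\[
\theta_j(t)=\frac1{2i}\sum_{k=1}^{n-1}\int_0^t\frac{w_{kj}\,d\bar w_{kj}-\bar w_{kj}\,dw_{kj}}{1+\sum_l|w_{lj}|^2},\qquad1\le j\le n.
\]
Put $P_{ij}=U_{1i}U_{nj}-U_{1j}U_{ni}$. We take $M=\mathbf U(n)$ and
\[
Z=\bigcup_j\{U_{nj}=0\}\ \cup\ \bigcup_{i<j}\{P_{ij}=0\},
\]
and we assume that $U(0)\notin Z$.

Since $w_{1i}-w_{1j}=P_{ij}/(U_{ni}U_{nj})$, the points $w_{11}(t),\dots,w_{1n}(t)$ of the Riemann sphere never collide. Once the path is closed as in Section \ref{sec:prelim}, they trace a pure spherical braid $\mathfrak b_t$. Its \emph{crossing number} $\operatorname{cr}(\mathfrak b_t)$ is the least number of crossings in a diagram of this braid. Equivalently, it is the word length of $\mathfrak b_t$ in the Artin generators $\sigma_1,\dots,\sigma_{n-1}$ of the spherical braid group.

\begin{theorem}\label{thm:flag}
Let $\Lambda_n=2n(n-1)(n-2)/\pi^2$. There is a constant $\beta_n$ such that, in distribution as $t\to+\infty$,
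\[
\Big(\frac{\theta_1(t)}t,\dots,\frac{\theta_n(t)}t,\ \frac{\operatorname{cr}(\mathfrak b_t)-\Lambda_nt\log t}t\Big)\longrightarrow\big(\mathcal C_1,\dots,\mathcal C_n,\ \mathcal S(\Lambda_n)+\beta_n\big).
\]
The $n+1$ limit variables are independent, and each $\mathcal C_j$ is a Cauchy variable with parameter $n-1$. Moreover, $\liminf_{t\to+\infty}\operatorname{cr}(\mathfrak b_t)/(t\log t)=\Lambda_n$ almost surely.
\end{theorem}

\begin{proof}
We first compute the volumes. Taking the span of $k$ given rows defines a Riemannian submersion, with connected isometric fibers, from $\mathbf U(n)$ to the Grassmannian $\mathrm{Gr}_k(\C^n)$. The induced metric is the Pl\"ucker metric in which projective lines have area $\pi$. The zero set of a $k\times k$ minor of these rows is the preimage of a reduced irreducible hyperplane section. The Grassmannian has complex dimension $k(n-k)$. By Wirtinger's formula, the volume of this zero set divided by the total volume is therefore $k(n-k)/\pi$. This gives
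\[
v=\frac{n-1}\pi\quad\text{for }\{U_{nj}=0\},\qquad v=\frac{2(n-2)}\pi\quad\text{for }\{P_{ij}=0\}.
\]
Any two of these sets meet in codimension at least three. We include these intersections in $\Sigma$, together with the preimages of the singular loci of the hyperplane sections.

The quotient of the spherical braid group by its center, which has order two, is the mapping class group of the sphere with $n$ punctures \cite{FM}. Let $\ell$ be the word length in this quotient for the generators $\sigma_i$, pulled back to $\Gamma$. Then $\operatorname{cr}(\mathfrak b_t)-\ell(\gamma_t)$ is bounded.

The image of $\Gamma$ is the whole pure mapping class group. Indeed, removing a set of codimension two induces a surjection on fundamental groups. The complement of the sets $\{P_{ij}=0\}$ is a bundle with connected fibers over the open subset of $\mathrm{Gr}_2(\C^n)$ where no Pl\"ucker coordinate vanishes. That open set is a $(\C^*)^{n-1}$-bundle over the moduli space of $n$ labeled points on the sphere. Thus $\ell$ is separating by Theorem \ref{thm:words}(iii).

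The configuration of points extends continuously across a generic point of $\{U_{nj}=0\}$. The meridians of this set therefore give the trivial braid. At a generic point of $\{P_{ij}=0\}$, exactly two points collide, and $w_{1i}-w_{1j}$ is a submersion to $\C$. The meridians of this set therefore give conjugates of $\sigma_1^{\pm2}$.

We claim that $\sigma_1^{2k}$ has length exactly $2|k|$ in the mapping class group. Deleting all strands but the first four does not increase the number of crossings, so we may assume that $n=4$. There is then a homomorphism to $\mathrm{PSL}_2(\mathbb Z)$ given by
\[
\sigma_1,\sigma_3\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\sigma_2\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
\]
Consider the tree dual to the Farey tessellation, and the midpoint of its edge dual to $(0,\infty)$. Each generator moves this point by $1$, while $\sigma_1^{2k}$ moves it by $2|k|$. This proves the claim. Hence $\ell(\mu^k)=2|k|+O(1)$ for the meridians $\mu$ of $\{P_{ij}=0\}$, and
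\[
\Lambda=\frac1{2\pi}\binom n2\,\frac{2(n-2)}\pi\,(2+2)=\Lambda_n.
\]

Let $\phi_j:\Gamma\to\R$ be the homomorphism given by the increment of $\arg U_{nj}$ along a loop. It equals $\pm2\pi$ on the meridians of $\{U_{nj}=0\}$, and it vanishes on all other meridians. By the decomposition of the connection form in \cite[Section 4.1]{BDKW}, the increment of $\arg U_{nj}$ on $[0,t]$ is $\theta_j(t)$ plus $\sqrt2$ times a standard Brownian motion. So $\theta_j(t)-\phi_j(\gamma_t)=o(t)$ in probability.

Apply Theorem \ref{thm:main} to $(\phi_1,\dots,\phi_n,\ell)$. The $n+1$ coordinates of the limit involve disjoint families of the processes $\mathcal S_j^\pm$, so they are independent. The last coordinate is a translate of $2\mathcal S(\Lambda_n/2)$, hence, in law, of $\mathcal S(\Lambda_n)$.

For $\phi_j$ we have $b(t)=0$. Since $\psi(z)+\psi(-z)=-\pi|z|$, the limit is a Cauchy variable with parameter $\pi v=n-1$, up to the drift. For the stationary process, $\phi_j(\gamma_t)$ has a symmetric law by reversibility, so this drift vanishes. The last assertion is Theorem \ref{thm:as}.
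\end{proof}

The first $n$ coordinates in Theorem \ref{thm:flag} recover the limit theorem of \cite{BDKW}. The same argument applies to $n\ge4$ independent Brownian motions on the unit sphere $\mathbb S^2$, started at distinct points. There $M=(\mathbb S^2)^n$, and each diagonal has $v=1/(2\pi)$. The crossing number of their braid therefore obeys the same totally skewed law and the same almost sure lower limit, with $\Lambda_n$ replaced by $n(n-1)/(2\pi^2)$.

\end{document}
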